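\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfq}{\mathbf{q}}
\newcommand{\bfr}{\mathbf{r}}
\newcommand{\bfs}{\mathbf{s}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
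\newcommand{\soc}{\operatorname{soc}}
\newcommand{\topp}{\operatorname{top}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{Counting Polynomials and Auslander--Reiten Meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
 Let $\cC$ be a $\tau$-category with finite residue fields.  We assume no ground field and no restriction on the representation type.  We prove that all Grassmannians of finite colength subfunctors of a representable functor have counting polynomials, which are computed from the Auslander--Reiten quiver by an explicit recursion.  The same polynomials count the extensions of finite length in any extriangulated category with almost split extensions.  As corollaries we obtain Hall polynomials for all triangulated categories of finite type and for Cohen--Macaulay modules of finite type in every dimension.  We also obtain counting polynomials for Quot schemes of simple curve singularities and of quotient surface singularities, and for Grassmannians over the preprojective algebra of any valued quiver.
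\end{abstract}

\keywords{counting polynomial, $\tau$-category, Hall polynomial, Quot scheme, valued quiver}

\maketitle

\tableofcontents

\section{Introduction and Main Results}\label{sec:intro}

Hall showed that the number of subgroups of a finite abelian $p$-group with prescribed type and cotype is a polynomial in $p$, see \cite{mac}.  Ringel \cite{ringel1} found such polynomials for representation-directed algebras and used them to construct quantum groups.  Since then their existence has been established one class at a time, for instance for affine quivers \cite{hub2,dengruan}, for representation-finite cluster-tilted algebras \cite{fu}, and for prinjective representations of posets of finite type \cite{kos}.  In derived and root categories of Dynkin quivers, Peng and Xiao \cite{pengxiao} treat triangles with an indecomposable term.

The same question arose in cluster theory.  Hubery's approach \cite{hub1} to skew-symmetrizable cluster characters assumed that Hall polynomials exist.  Rupel \cite{rupel} removed this assumption by showing that the Grassmannians of a rigid valued representation have counting polynomials.  He then asked for further categories, such as cluster categories, in which Grassmannians of subobjects are counted by polynomials.

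Polynomial counts are also known for some spaces that look quite different.  These include Nakajima's quiver varieties \cite{nak,hausel,bsv}, the ideals of finite index in $\ZZ_p[[t]]$ \cite{segal}, and the Quot schemes of certain plane curve singularities \cite{huangjiang}.  We will show that a single recursion governs counts of all these kinds.  Its only input is the meshes of an Auslander--Reiten quiver.

Let $\cC$ be a Krull--Schmidt category and $I$ its set of isoclasses of indecomposable objects.  For $X\in I$ let $S_X$ be the simple quotient of $h_X=\cC(-,X)$, and let $q_X$ be the cardinality of the residue ring of $\End(X)$.  For an object $C$ write $[C]$ for its vector of multiplicities.  Our Grassmannians are the sets
\[Gr^C_{\bfu,\bfs}=\Big\{F\subset h_C\ :\ h_C/F \text{ has finite length, composition multiplicities $\bfu$, and socle }\textstyle\bigoplus_X S_X^{s_X}\Big\}.\]
Suppose that each $X$ in a subset $I_0\subset I$ is the end of a \emph{mesh} $\tau X\to\theta X\to X$.  For $\bfu,\bfs$ supported on $I_0$ put
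\begin{equation}\label{eq:w}
 \bfr_X=[\tau X]-[\theta X]+[X],\qquad \bfw(\bfu,\bfs)=[C]+\sum_X s_X[\tau X]-\sum_X u_X\bfr_X.
\end{equation}
We define polynomials $P^C_{\bfu,\bfs}\in\ZZ[T_X:X\in I_0]$ by $P^C_{0,0}=1$, by $P^C_{\bfu,0}=0$ for $\bfu\ne0$, and for $\bfs\ne0$ by
\begin{equation}\label{eq:recursion}
 P^C_{\bfu,\bfs}=\sum_{\bfs\le\bft\le\bfu}\ \prod_X(-1)^{t_X-s_X}T_X^{\binom{t_X-s_X}{2}}\cdot\qbin{\bft}{\bfs}\sum_{\bfs'\le\bfu-\bft}\qbin{\bfw(\bfu-\bft,\bfs')}{\bft}P^C_{\bfu-\bft,\bfs'}.
\end{equation}
The brackets are products of Gaussian binomial coefficients, see Section~\ref{sec:notation}.  These polynomials depend only on the vectors $[C]$, $[\theta X]$ and $[\tau X]$.

Our first main result concerns the $\tau$-categories of Iyama \cite{iyama1}, whose definition we recall in Section~\ref{sec:tau}.  Examples are modules over any artin algebra, lattices over an order in a semisimple algebra over a local field, reflexive modules over a complete normal surface singularity, and mesh categories.

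\begin{theorem}\label{th:main}
 Let $\cC$ be a $\tau$-category in which every $q_X$ is finite.  Then $|Gr^C_{\bfu,\bfs}|=P^C_{\bfu,\bfs}(\bfq)$ for all $C$, $\bfu$ and $\bfs$.
\end{theorem}

The second main result concerns the extriangulated categories of Nakaoka and Palu \cite{np}, which include all exact and all triangulated categories.  The \emph{defect} of an extension $\delta\in\EE(C,A)$ is the image of the induced map $h_C\to\EE(-,A)$.

\begin{theorem}\label{th:ext}
 Let $\cC$ be a Krull--Schmidt extriangulated category.  Assume that every non-projective $X\in I$ has $q_X$ finite and is the end of an almost split conflation $\tau X\to\theta X\to X$.  Fix objects $A$ and $C$, and let $a_X$ be the multiplicity of $\tau X$ in $A$.  For $\bfu$ supported on the non-projective indecomposables, consider the extensions $\delta\in\EE(C,A)$ whose defect has finite length and composition multiplicities $\bfu$.
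 \begin{enumerate}
  \item Each of them has middle term $B$ given by $[B]=[A]+[C]-\sum_Xu_X\bfr_X$.
  \item Their number is the value at $\bfq$ of
  \[H^{\bfu}_{CA}=\sum_{\bfs\le\bfu}P^C_{\bfu,\bfs}\prod_X\Big(T_X^{a_X(u_X-s_X)}\prod_{j=0}^{s_X-1}\big(T_X^{a_X}-T_X^j\big)\Big).\]
 \end{enumerate}
\end{theorem}

In finite type every defect has finite length.  Write $\EE(C,A)_B$ for the set of extensions with middle term isomorphic to $B$.

\begin{corollary}\label{cor:hall}
 Let $\cC$ be one of the following categories.
 \begin{enumerate}
  \item A Krull--Schmidt triangulated category with finite morphism sets and finitely many indecomposables.
  \item The maximal Cohen--Macaulay modules over a complete local Cohen--Macaulay ring of finite Cohen--Macaulay type, of any dimension, with finite residue field.
  \item The lattices over an order of finite lattice type in a semisimple algebra over a local field.
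  \item More generally, a Krull--Schmidt extriangulated category with finitely many indecomposables, finite groups $\EE(C,A)$, enough projectives and injectives, and sink and source morphisms.
 \end{enumerate}
 Then $|\EE(C,A)_B|=H^B_{CA}(\bfq)$ for an integer polynomial $H^B_{CA}$ which depends only on the Auslander--Reiten quiver and on $[A]$, $[B]$ and $[C]$.
\end{corollary}

Case (1) contains the cluster categories and root categories of all valued Dynkin quivers, with arbitrary objects $A,B,C$.  It also contains categories that have no algebraic model or no ground field.  Case (4) includes modules over finite rings of finite representation type.  For algebras over a field, Riedtmann's formula turns that special case into the statement conjectured in \cite{ringel1}.  In every case the count is insensitive to whether the category is standard, and to whether it has equal or mixed characteristic.

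Theorem~\ref{th:main} has two consequences that are not about extensions.  Let $\FF$ be a finite field and $\FF_r$ its extension of degree $r$.

\begin{corollary}\label{cor:quot}
 Let $\Lambda$ be either an $\FF[[t]]$-order of finite lattice type in a semisimple algebra, or the invariant ring $\FF[[x,y]]^G$ of a finite group $G\subset GL_2(\FF)$ whose order is invertible in $\FF$.  Let $C$ be a $\Lambda$-lattice, respectively a reflexive $\Lambda$-module.  Write $q_X=|\FF|^{d_X}$ for the indecomposable modules $X$ of this kind.  For each $n$ there is a polynomial $R_n^C\in\ZZ[T]$ with the following property: whenever $r$ is prime to all $d_X$, the module $C\otimes_\FF\FF_r$ has exactly $R^C_n(|\FF_r|)$ submodules of codimension $n$.
\end{corollary}

This covers the Quot schemes of all torsion-free modules over the simple curve singularities.

\begin{corollary}\label{cor:preproj}
 Let $(Q,\bfd)$ be a valued quiver without isolated vertices, and let $\Pi$ be the completed preprojective algebra of its species over $\FF$.  Let $C$ be a finitely generated projective $\Pi$-module.  The number of submodules of $C$ whose quotient has dimension vector $\bfu$ is a polynomial in $|\FF|$.  This polynomial depends only on $\bfu$, $[C]$, $\bfd$ and the Cartan matrix.
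\end{corollary}

For equally valued quivers these Grassmannians are Nakajima's Lagrangian varieties, and the statement is known \cite{bsv}.

We should say what is not proved here.  The finite length hypothesis in Theorem~\ref{th:ext} cannot be dropped.  Indeed, the numbers $|\EE(C,A)_B|$ for quivers determine the point counts of quiver Grassmannians, and every projective variety is a quiver Grassmannian \cite{reineke}.  We also prove nothing about the signs of coefficients.  In particular we do not settle positivity for skew-symmetrizable quantum cluster algebras.

The paper is organized as follows.  Section~\ref{sec:grass} reduces the count of $Gr^C_{\bfu,\bfs}$ to a formula for the number of generators of a subfunctor.  In Section~\ref{sec:tau} we prove this formula for $\tau$-categories and deduce Theorem~\ref{th:main} and Corollaries~\ref{cor:quot} and~\ref{cor:preproj}.  In Section~\ref{sec:ext} we prove it for extriangulated categories and deduce Theorem~\ref{th:ext} and Corollary~\ref{cor:hall}.

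\subsection{Notation}\label{sec:notation}
All categories are essentially small, and $J$ denotes the radical of $\cC$.  Bold letters denote finitely supported integer vectors indexed by $I$, ordered coordinatewise.  The vectors $\bfu,\bfs,\bft$ are always nonnegative.  We write $\qbin{\bfa}{\bft}$ for the product, over those $X$ with $t_X>0$, of the Gaussian binomial coefficients $\qbin{a_X}{t_X}$ in the variable $T_X$.  Such a factor is zero if $a_X<t_X$.  Evaluation at $\bfq$ means the substitution $T_X=q_X$.

\section{Acknowledgements}

Several ingredients come from earlier work.  The study of morphisms through subfunctors of $h_C$, and the link between the socle of the quotient and the kernel of the morphism, are due to Auslander \cite{aus}; see also \cite{ringel2}.  Auslander algebras were applied to quiver Grassmannians in \cite{cbs}, and to counting sublattices in \cite{iyama2}.  On a smooth surface, Proposition~\ref{prop:top} is the relation between generators and socle used by Ellingsrud and Lehn \cite{el}.  Lemma~\ref{lem:middle} refines the known fact that almost split conflations generate the relations of the Grothendieck group, see \cite{pppp}.  Counting a correspondence with Grassmannian fibres from both sides is familiar from Nakajima's work \cite{nak}.  The step we add is to do this at all vertices at once while recording the socle, so that the recursion closes without any directedness assumption.

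\section{Grassmannians of Subfunctors}\label{sec:grass}

By a functor we mean an additive contravariant functor from $\cC$ to abelian groups.  The simple functors are the $S_X=h_X/J(-,X)$.  The functor $S_X$ vanishes on indecomposables other than $X$, and both $S_X(X)$ and $\End(S_X)$ have $q_X$ elements.  Hence a functor $Z$ of finite length with composition multiplicities $\bfu$ satisfies
\begin{equation}\label{eq:size}
 |Z(X)|=q_X^{u_X}\quad\text{for }X\in I.
\end{equation}

For a functor $M$, let $JM$ be the sum of the images of the maps $M(f)$ with $f\in J$.  Then $M/JM$ is the largest semisimple quotient of $M$, and we write $\topp_YM$ for the multiplicity of $S_Y$ in it.  Dually, $(\soc M)(X)$ consists of the elements of $M(X)$ killed by all radical morphisms ending in $X$.

\begin{proposition}\label{prop:count}
 Fix $C$ and assume that $q_X$ is finite for all $X\in I_0$.  Suppose that
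 \begin{equation}\label{eq:top}
  \topp_YF=w_Y(\bfu,\bfs)\quad\text{for all }Y\in I_0\text{ and }F\in Gr^C_{\bfu,\bfs},
 \end{equation}
 whenever $\bfu$ is supported on $I_0$.  Then $|Gr^C_{\bfu,\bfs}|=P^C_{\bfu,\bfs}(\bfq)$ for all $\bfu,\bfs$ supported on $I_0$.
\end{proposition}

\begin{proof}
 We use induction on $\sum u_X$ and evaluate all brackets at $\bfq$.  The Grassmannian is empty unless $\bfs\le\bfu$.  A nonzero functor of finite length has nonzero socle, so the claim holds for $\bfs=0$.  This includes the case $\bfu=0$.

 Fix $\bft$ with $0\ne\bft\le\bfu$.  Consider the pairs $F\subset F'\subset h_C$ such that $h_C/F$ has composition multiplicities $\bfu$ and $F'/F\cong\bigoplus_XS_X^{t_X}$.

 If $F\in Gr^C_{\bfu,\bfs}$ is given, then $F'$ corresponds to a subfunctor of type $\bft$ in $\soc(h_C/F)$.  There are $\qbin{\bfs}{\bft}$ of these.

 If $F'\in Gr^C_{\bfu-\bft,\bfs'}$ is given, then $F$ corresponds to a quotient of type $\bft$ of $F'/JF'$.  By \eqref{eq:top} there are $\qbin{\bfw(\bfu-\bft,\bfs')}{\bft}$ of these.  Therefore
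 \begin{equation}\label{eq:double}
  \sum_{\bfs\le\bfu}\qbin{\bfs}{\bft}\,|Gr^C_{\bfu,\bfs}|=\sum_{\bfs'\le\bfu-\bft}\qbin{\bfw(\bfu-\bft,\bfs')}{\bft}\,|Gr^C_{\bfu-\bft,\bfs'}|.
 \end{equation}
 The right side is finite by induction.  Taking $\bft=\bfs$ shows that $Gr^C_{\bfu,\bfs}$ is finite for $\bfs\ne0$.

 Now apply, in each coordinate, the inversion formula
 \[\sum_{t=s}^{m}(-1)^{t-s}q^{\binom{t-s}{2}}\qbin{t}{s}\qbin{m}{t}=\delta_{sm}.\]
 It expresses $|Gr^C_{\bfu,\bfs}|$ through the left sides of \eqref{eq:double} with $\bfs\le\bft\le\bfu$.  For $\bfs\ne0$ all these $\bft$ are nonzero, so we may substitute the right sides.  By induction the result is the value of \eqref{eq:recursion} at $\bfq$.
\end{proof}

\section{Counting Polynomials for $\tau$-Categories}\label{sec:tau}

A \emph{sink sequence} of $X\in I$ is a complex $\tau X\to\theta X\to X$ for which
\[h_{\tau X}\longrightarrow h_{\theta X}\longrightarrow h_X\longrightarrow S_X\longrightarrow0\]
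is the beginning of a minimal projective resolution.  A \emph{source sequence} $Y\to\theta^-Y\to\tau^-Y$ of $Y\in I$ is defined dually, using covariant functors.  Both are unique up to isomorphism.

\begin{definition}\cite{iyama1,inp}
 A Krull--Schmidt category is a \emph{$\tau$-category} if the following conditions hold.
 \begin{enumerate}
  \item Every indecomposable object has a sink sequence and a source sequence.
  \item If $\tau X\ne0$, then $\tau X$ is indecomposable and the sink sequence of $X$ is its source sequence.
  \item If $\tau^-Y\ne0$, then $\tau^-Y$ is indecomposable and the source sequence of $Y$ is its sink sequence.
 \end{enumerate}
\end{definition}

In this section $\cC$ is a $\tau$-category with all $q_X$ finite.  We take $I_0=I$, and the meshes are the sink sequences.

\subsection{Generators of a Subfunctor}

\begin{lemma}\label{lem:valuations}
 For $X,Y\in I$ we have $q_X^{[\theta^-Y]_X}=q_Y^{[\theta X]_Y}$.  If $\tau X\ne0$, then $q_{\tau X}=q_X$.
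\end{lemma}

\begin{proof}
 The maps $h_{\theta X}\to J(-,X)$ and $\cC(\theta^-Y,-)\to J(Y,-)$ are projective covers.  So both sides of the first equation are the cardinality of $J(Y,X)/J^2(Y,X)$.

 If $\tau X\ne0$, the sink sequence of $X$ gives a minimal resolution on both sides.  Its ring of chain endomorphisms therefore surjects onto $\End(X)$ and onto $\End(\tau X)$.  By minimality, a chain endomorphism is invertible at one end exactly when it is invertible at the other.  Thus the two residue fields are quotients of this ring by the same ideal.
\end{proof}

\begin{proposition}\label{prop:top}
 Every $F\in Gr^C_{\bfu,\bfs}$ satisfies $\topp_YF=w_Y(\bfu,\bfs)$ for all $Y\in I$.
\end{proposition}

\begin{proof}
 Write $Y'=\tau^-Y$.  Evaluating a functor $M$ on the source sequence of $Y$ gives a complex
 \[M(Y')\longrightarrow M(\theta^-Y)\longrightarrow M(Y).\]
 Denote its homology groups, from left to right, by $H_2(M)$, $H_1(M)$ and $H_0(M)$.

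 Every radical morphism starting in $Y$ factors through $Y\to\theta^-Y$, so $H_0(M)=(M/JM)(Y)$.  Every radical morphism ending in $Y'$ factors through $\theta^-Y\to Y'$, so $H_2(M)=(\soc M)(Y')$.  By the definition of a source sequence, $H_1(h_C)=0$.

 Put $Z=h_C/F$.  The complex depends exactly on $M$, so there is an exact sequence
 \[0\longrightarrow H_1(Z)\longrightarrow H_0(F)\longrightarrow H_0(h_C)\longrightarrow H_0(Z)\longrightarrow0.\]
 Combining this with the multiplicative Euler characteristic of the complex for $Z$ gives
 \[|H_0(F)|=|H_0(h_C)|\,\frac{|H_1(Z)|}{|H_0(Z)|}=q_Y^{[C]_Y}\,\frac{|H_2(Z)|\,|Z(\theta^-Y)|}{|Z(Y)|\,|Z(Y')|}.\]
 By \eqref{eq:size} and Lemma~\ref{lem:valuations} each factor is a power of $q_Y$.  Comparing exponents we get
 \[\topp_YF=[C]_Y+s_{Y'}+\sum_X[\theta X]_Y\,u_X-u_Y-u_{Y'},\]
 where the terms indexed by $Y'$ are omitted if $Y'=0$.  We have $\tau X\cong Y$ exactly when $X\cong Y'$, so the right side is $w_Y(\bfu,\bfs)$.
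\end{proof}

\noindent Together with Proposition~\ref{prop:count}, this completes the proof of Theorem~\ref{th:main}.

\subsection{Quot Schemes}

The socle condition lets us pass from subfunctors to ordinary submodules.

\begin{proposition}\label{prop:quot}
 Assume that $I$ is finite.  Let $R$ be an object, $I_R\subset I$ its set of indecomposable summands, and $\Lambda=\End(R)$.  Suppose that for each $X\in I$ the $\Lambda$-module $\cC(R,X)$ is generated by $g$ elements.  Then $F\mapsto F(R)$ is a bijection from
 \[\bigsqcup\big\{Gr^C_{\bfu,\bfs}\ :\ \bfu|_{I_R}=\bfe,\ \bfs\text{ supported on }I_R\big\}\]
 to the set of submodules $L\subset\cC(R,C)$ whose quotient has finite length and composition multiplicities $\bfe$.  If $F$ corresponds to $L$, then $q_X^{u_X}\le|\cC(R,C)/L|^g$ for all $X\in I$.
\end{proposition}

\begin{proof}
 Given $L$, define
 \[F_L(X)=\{f\in\cC(X,C): f\circ\cC(R,X)\subset L\}.\]
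 This is the largest subfunctor of $h_C$ whose value at $R$ is $L$.  The group $(h_C/F_L)(X)$ embeds in $\Hom_\Lambda(\cC(R,X),\cC(R,C)/L)$.  This gives the stated bound and shows that $h_C/F_L$ has finite length.  By maximality no nonzero subfunctor of $h_C/F_L$ vanishes at $R$, so its socle is supported on $I_R$.

 Conversely, suppose that $h_C/F$ has finite length and socle supported on $I_R$, and put $L=F(R)$.  Then $F_L/F$ is a subfunctor of $h_C/F$ vanishing at $R$.  Its socle is zero, so $F=F_L$.

 Finally, evaluation at $R$ is exact.  It sends the $S_X$ with $X\in I_R$ to the simple $\Lambda$-modules and kills the other $S_X$.  So the quotient by $F(R)$ has composition multiplicities $\bfu|_{I_R}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quot}]
 In both cases the category $\cC$ of lattices or reflexive modules has finitely many indecomposables and is a $\tau$-category.  The latter holds for Cohen--Macaulay modules over any isolated singularity of dimension at most two, commutative or not; see \cite{iyama1} and the introduction of \cite{inp}.

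 Let $\cC_r$ be obtained by tensoring all morphism spaces with $\FF_r$.  Since $r$ is prime to $d_X$, the ring $\End(X)\otimes\FF_r$ is local with residue field of cardinality $|\FF_r|^{d_X}$.  Thus $\cC_r$ has the same indecomposables as $\cC$, and its radical is $J\otimes\FF_r$.  Sink and source sequences remain exact and minimal.  So $\cC_r$ is a $\tau$-category with the same meshes.

 Apply Proposition~\ref{prop:quot} to $\cC_r$ with $R=\Lambda$.  The simple $\Lambda$-modules stay simple, so having codimension $n$ is a linear condition on $\bfe$ that does not depend on $r$.  The number $g$ does not depend on $r$ either, and the bound reads $d_Xu_X\le gn$.  Hence the same finite set of pairs $(\bfu,\bfs)$ can be used for every $r$.  By Theorem~\ref{th:main} we may take for $R^C_n$ the sum of the $P^C_{\bfu,\bfs}$ over this set, with $T_X=T^{d_X}$.
\end{proof}

\subsection{Preprojective Algebras and Regular Rings}

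\begin{proof}[Proof of Corollary~\ref{cor:preproj}]
 Let $(b_{ij})$ be the exchange matrix of $(Q,\bfd)$, and let $P_i$ be the indecomposable projective $\Pi$-modules.  The algebra $\Pi$ has one quadratic relation at each vertex.  These relations give complexes
 \[P_i\longrightarrow\bigoplus_jP_j^{|b_{ji}|}\longrightarrow P_i\]
 which are both sink and source sequences.  This is the fact that a complete mesh category is a $\tau$-category \cite{iyama1}.  Functors on the category of finitely generated projective modules are $\Pi$-modules, and $q_{P_i}=|\FF|^{d_i}$.  By Theorem~\ref{th:main} the required polynomial is $\sum_{\bfs}P^C_{\bfu,\bfs}$, with $T_{P_i}=T^{d_i}$.
\end{proof}

\begin{remark}
 Let $\Gamma$ be a regular local ring of dimension two with residue field $\FF_q$.  The Koszul complex makes the free $\Gamma$-modules into a $\tau$-category with the single mesh $\Gamma\to\Gamma^2\to\Gamma$.  For $C=\Gamma$ we get $w(u,s)=1+s$, and \eqref{eq:recursion} gives
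 \[P_{1,1}=1,\qquad P_{2,1}=T+1,\qquad P_{3,1}=T^2+T,\qquad P_{3,2}=1.\]
 So there are $q^2+q+1$ ideals of colength three, as expected.  More generally, the number of ideals with given colength and given number of generators is the same for $\ZZ_p[[t]]$ as for $\FF_p[[x,y]]$.
\end{remark}

\section{Extensions and Hall Polynomials}\label{sec:ext}

Let $(\cC,\EE)$ be a Krull--Schmidt extriangulated category.  We write $g\delta$ and $\delta f$ for the pushout and pullback of an extension $\delta$.  We use the following facts from \cite{np}.
\begin{enumerate}
 \item[(E1)] If the conflation $A\xrightarrow{x}B\xrightarrow{y}C$ realizes $\delta$, then the following sequences are exact:
 \begin{gather*}
  h_A\longrightarrow h_B\longrightarrow h_C\xrightarrow{\ f\mapsto\delta f\ }\EE(-,A)\longrightarrow\EE(-,B),\\
  \cC(C,-)\longrightarrow\cC(B,-)\longrightarrow\cC(A,-)\xrightarrow{\ g\mapsto g\delta\ }\EE(C,-)\longrightarrow\EE(B,-).
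 \end{gather*}
 \item[(E2)] Direct sums of conflations are conflations, and composites of deflations are deflations.
 \item[(E3)] Suppose that $A\xrightarrow{x_i}B_i\to C_i$ realizes $\delta_i$ for $i=1,2$.  Then there is an object $M$ with a conflation $B_1\to M\to C_2$ realizing $x_1\delta_2$ and a conflation $B_2\to M\to C_1$ realizing $x_2\delta_1$.  This is the dual of \cite[Proposition 3.15]{np}.
\end{enumerate}
We write $Z_\delta\subset\EE(-,A)$ for the defect of $\delta$, and $F_\delta\subset h_C$ for the kernel of $h_C\to Z_\delta$.  By (E1), $F_\delta$ is the image of $h_B$.

\subsection{Almost Split Extensions}

An object $X$ is \emph{projective} if $\EE(X,-)=0$.  Let $I_0$ be the set of non-projective indecomposables.  A nonzero extension $\varepsilon\in\EE(X,Y)$ between indecomposables is \emph{almost split} if $\varepsilon f=0$ for all $f\in J(-,X)$ and $g\varepsilon=0$ for all $g\in J(Y,-)$.

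Until Section~\ref{sec:finite} we assume the hypotheses of Theorem~\ref{th:ext}.  For $X\in I_0$ we fix an almost split extension $\varepsilon_X$, realized by
\[\tau X\xrightarrow{\ \alpha_X\ }\theta X\xrightarrow{\ \beta_X\ }X.\]
By (E1), the radical morphisms ending in $X$ are exactly those which factor through $\beta_X$.  Likewise the radical morphisms starting in $\tau X$ are exactly those which factor through $\alpha_X$.

\begin{lemma}\label{lem:socle}
 Let $X\in I_0$ and let $A$ be any object.
 \begin{enumerate}
  \item The map $g\mapsto g\varepsilon_X$ induces a bijection from $\cC(\tau X,A)/J(\tau X,A)$ to $(\soc\EE(-,A))(X)$.
  \item We have $q_{\tau X}=q_X$.  Hence $S_X$ has multiplicity $[A]_{\tau X}$ in $\soc\EE(-,A)$.
  \item The map $\tau:I_0\to I$ is injective.
 \end{enumerate}
\end{lemma}

\begin{proof}
 By (E1), the kernel of $g\mapsto g\varepsilon_X$ is $J(\tau X,A)$, and its image consists of the $\eta$ with $\eta\beta_X=0$.  This proves (1).

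 By (1), $\End(\tau X)\varepsilon_X$ is the set of elements of $\EE(X,\tau X)$ killed by the radical on the right.  It therefore contains $\varepsilon_X\End(X)$.  The dual argument gives the opposite inclusion.  These two sets have $q_{\tau X}$ and $q_X$ elements respectively, which proves (2).

 Suppose $\tau X=\tau X'$.  Then $\alpha_X\varepsilon_{X'}=0$, so $\varepsilon_{X'}=\varepsilon_Xf$ for some $f:X'\to X$.  Since $\varepsilon_{X'}\ne0$, the map $f$ is not radical, and so it is an isomorphism.
\end{proof}

\subsection{Defects of Finite Length}

A defect vanishes on projective objects, so its composition factors are indexed by $I_0$.  We first prove Theorem~\ref{th:ext}(1).

\begin{lemma}\label{lem:middle}
 Let $A\xrightarrow{x}B\to C$ realize $\delta$.  If $Z_\delta$ has finite length and composition multiplicities $\bfu$, then
 \[[A]+[C]-[B]=\sum_Xu_X\bfr_X.\]
\end{lemma}

\begin{proof}
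 We use induction on the length.  If $Z_\delta=0$, then $\delta=0$ and $B\cong A\oplus C$.

 Otherwise choose a simple subfunctor $S\cong S_X$ of $Z_\delta$, generated by $\eta\in\EE(X,A)$.  By Lemma~\ref{lem:socle}(1) we have $\eta=g\varepsilon_X$ for a section $g$.  Write $A=\tau X\oplus A'$ with $g$ the first inclusion.  Then $\eta$ is realized by
 \[A\xrightarrow{\ \alpha\ }A''\longrightarrow X,\qquad A''=\theta X\oplus A',\quad \alpha=\alpha_X\oplus1.\]
 By (E1), the kernel of $\EE(-,A)\to\EE(-,A'')$ is the subfunctor generated by $\eta$, namely $S$.  Hence $Z_{\alpha\delta}\cong Z_\delta/S$.

 Apply (E3) to $\delta$ and $\eta$.  We get an object $M$ which is the middle term of both $\alpha\delta$ and $x\eta$.  Since $\eta$ lies in $Z_\delta$, (E1) gives $x\eta=0$.  Thus $M\cong B\oplus X$, and
 \[[A]+[C]-[B]=\big([A'']+[C]-[M]\big)+\bfr_X.\]
 The claim follows by applying the induction hypothesis to $\alpha\delta$.
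\end{proof}

\begin{proposition}\label{prop:minimal}
 Let $F\in Gr^C_{\bfu,\bfs}$ with $\bfu$ supported on $I_0$.  Then $F=F_\delta$ for an extension $\delta\in\EE(C,A_0)$ such that
 \[[A_0]=\sum_Xs_X[\tau X]\qquad\text{and}\qquad\soc Z_\delta=\soc\EE(-,A_0).\]
 Moreover $\topp_YF=w_Y(\bfu,\bfs)$ for all $Y\in I$.
\end{proposition}

\begin{proof}
 We first show, by induction on the colength, that $F$ is the image of $h_y$ for some deflation $y$.  For $F=h_C$ take the identity.

 Otherwise choose $F'\supset F$ with $F'/F\cong S_X$.  By induction $F'$ is the image of $h_{y'}$ for a deflation $y':B'\to C$.  The composite $h_{B'}\to F'\to S_X$ is induced by a retraction $B'\to X$, so we may write $B'=X\oplus B''$.  Its kernel is the image of the map induced by $\beta_X\oplus1:\theta X\oplus B''\to B'$.  Thus $F$ is the image of the map induced by $y'\circ(\beta_X\oplus1)$, which is a deflation by (E2).

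 So $F=F_\delta$ for some $\delta\in\EE(C,A_0)$.  Choose $\delta$ so that $A_0$ has as few indecomposable summands as possible, and let $A_0\xrightarrow{x}B\to C$ realize it.  Then
 \begin{equation}\label{eq:minimal}
  p\delta\ne0\quad\text{for every retraction $p$ of $A_0$ onto an indecomposable object.}
 \end{equation}
 Indeed, if $p\delta=0$ then $\delta$ comes from an extension of $C$ by the summand $\ker p$, and this extension determines the same subfunctor $F$.

 If $x$ were not radical, some composite $p'x$ would be a retraction onto an indecomposable.  Since $p'x\delta=0$, this would contradict \eqref{eq:minimal}.  So $x$ is radical.

 For any $g:\tau X\to A_0$ the map $xg$ is therefore radical, and $xg\varepsilon_X=0$.  By (E1), $g\varepsilon_X$ lies in $Z_\delta$.  Lemma~\ref{lem:socle} now gives $\soc Z_\delta=\soc\EE(-,A_0)$ and $s_X=[A_0]_{\tau X}$.

 Next let $p:A_0\to Y$ be a retraction onto an indecomposable.  By \eqref{eq:minimal}, $Z_{p\delta}$ is a nonzero quotient of $Z_\delta$, so it has a simple subfunctor $S_X$.  This lies in $\EE(-,Y)$, so $Y\cong\tau X$ by Lemma~\ref{lem:socle}(1).  Since $\tau$ is injective, we conclude that $[A_0]=\sum_Xs_X[\tau X]$.

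 Finally, the kernel of the surjection $h_B\to F$ is the image of $h_x$, which lies in $J(-,B)$.  Hence $\topp_YF=[B]_Y$.  By Lemma~\ref{lem:middle},
 \[[B]=[A_0]+[C]-\sum_Xu_X\bfr_X=\bfw(\bfu,\bfs).\qedhere\]
\end{proof}

Thus Proposition~\ref{prop:count} applies and gives $|Gr^C_{\bfu,\bfs}|=P^C_{\bfu,\bfs}(\bfq)$.  It remains to count the extensions that determine a given subfunctor.

\begin{lemma}\label{lem:fibre}
 Let $F\in Gr^C_{\bfu,\bfs}$ with $\bfu$ supported on $I_0$, and put $a_X=[A]_{\tau X}$.  The number of $\delta\in\EE(C,A)$ with $F_\delta=F$ is
 \[\prod_X\Big(q_X^{a_X(u_X-s_X)}\prod_{j=0}^{s_X-1}\big(q_X^{a_X}-q_X^j\big)\Big).\]
\end{lemma}

\begin{proof}
 Put $Z=h_C/F$ and $G=\EE(-,A)$.  By Yoneda's lemma we are counting the monomorphisms $Z\to G$.

 We claim that restriction $\Hom(Z,G)\to\Hom(\soc Z,G)$ is surjective.  By Proposition~\ref{prop:minimal} we may regard $Z$ as a subfunctor of $\EE(-,A_0)$, where $A_0=\bigoplus_i\tau X_i$.  Its socle is then the direct sum of the simple functors generated by the $\varepsilon_{X_i}$.  By Lemma~\ref{lem:socle}(1), a morphism $\soc Z\to G$ sends $\varepsilon_{X_i}$ to $g_i\varepsilon_{X_i}$ for some $g_i:\tau X_i\to A$.  The map $(g_i):A_0\to A$ induces an extension of this morphism to $Z$, which proves the claim.

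 The kernel of restriction is $\Hom(Z/\soc Z,G)$.  We have $|\Hom(S_X,G)|=q_X^{a_X}$ by Lemma~\ref{lem:socle}(2).  Induction on the length therefore gives $|\Hom(Z,G)|=\prod_Xq_X^{a_Xu_X}$, and each fibre of the restriction map has $\prod_Xq_X^{a_X(u_X-s_X)}$ elements.

 A morphism $Z\to G$ is injective exactly when it is injective on $\soc Z$.  The number of injections $S_X^{s_X}\to S_X^{a_X}$ is $\prod_{j<s_X}(q_X^{a_X}-q_X^j)$.  The result follows.
\end{proof}

\noindent Summing over $F$ and $\bfs$ completes the proof of Theorem~\ref{th:ext}.

\subsection{Categories of Finite Type}\label{sec:finite}

\begin{lemma}\label{lem:exist}
 Suppose that $I$ is finite and that all groups $\EE(C,A)$ are finite.  Then the hypotheses of Theorem~\ref{th:ext} hold, and every defect has finite length.
\end{lemma}

\begin{proof}
 Each functor $\EE(-,A)$ takes finite values on the finitely many indecomposables, so it has finite length.

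 Let $X\in I_0$ and let $W_0$ be the direct sum of all indecomposables.  The group $\EE(X,W_0)$ is a nonzero finite module over $\End(X)$, so $q_X$ is finite.  It is also a finite module over $\End(W_0)$, so it has a nonzero element killed by the radical of that ring.  A nonzero component of this element is an extension $\varepsilon\in\EE(X,Y)$ with $Y\in I$ and $J(Y,-)\varepsilon=0$.

 Suppose that $\varepsilon f\ne0$ for some $f\in J(W,X)$.  The inflation $x$ in a conflation realizing $\varepsilon f$ is not a section, so it is radical and $x\varepsilon=0$.  By (E1) we get $\varepsilon=\varepsilon fh$ for some $h:X\to W$.  As $1-fh$ is invertible, this forces $\varepsilon=0$, a contradiction.  Hence $\varepsilon$ is almost split.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hall}]
 The first three cases are instances of the fourth.  In a triangulated category every morphism $0\to C$ is a deflation and every morphism $A\to0$ is an inflation, so there are enough projectives and injectives.  Sink and source morphisms exist there by Lemma~\ref{lem:exist} and its dual.  In cases (2) and (3) the singularity is isolated, so the extension groups are finite.  Duality with respect to the canonical module provides enough injectives.  Sink and source morphisms exist because there are finitely many indecomposables and the morphism modules are noetherian.

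 In case (4), let $\underline{h}_C$ be the quotient of $h_C$ by the morphisms that factor through a projective.  It is the defect of a deflation from a projective onto $C$, so it has finite length by Lemma~\ref{lem:exist}.  Let $\bfv$ be its vector of composition multiplicities.  Every defect $Z_\delta$ with $\delta\in\EE(C,A)$ is a quotient of $\underline{h}_C$.  By Theorem~\ref{th:ext}, $|\EE(C,A)_B|$ is therefore the value at $\bfq$ of
 \[H^B_{CA}=\sum_{\bfu}H^\bfu_{CA},\qquad\text{summed over all }\bfu\le\bfv\text{ with }\sum_Xu_X\bfr_X=[A]+[C]-[B].\]

 The summands depend only on the meshes and on $[A]$ and $[C]$.  For the range of summation we use a theorem of Iyama, Nakaoka and Palu \cite[Section 7]{inp}.  It states that if a Krull--Schmidt extriangulated category has enough projectives and injectives and has sink and source morphisms, then its stable category is a $\tau$-category, and the radical layers of the functors $\underline{h}_C$ are determined by the Auslander--Reiten quiver.  Hence $\bfv$ depends only on the quiver and on $[C]$.
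\end{proof}

The recursion \eqref{eq:recursion} has signs, and we see no reason for an individual $P^C_{\bfu,\bfs}$ to have nonnegative coefficients.  By analogy with the conjecture in \cite{rupel} for rigid valued representations, we expect the signs to disappear once the socle is forgotten.

\begin{conjecture}
 Let $\cC$ be a $\tau$-category with $q_X=q^{d_X}$ for all $X$.  After the substitution $T_X=T^{d_X}$, each polynomial $\sum_\bfs P^C_{\bfu,\bfs}$ has nonnegative coefficients.
\end{conjecture}

\end{document}
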